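\documentclass[10pt,reqno,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[totalwidth=14cm,totalheight=22cm]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\AdS}{\widetilde{AdS}^{n,1}}
\newcommand{\Hm}{\mathcal{H}_m}
\newcommand{\Sq}{\mathcal{S}}
\newcommand{\tn}{\widetilde{\nabla}}
\newcommand{\ub}{\underline{u}}
\newcommand{\Nb}{\underline{N}}
\newcommand{\hb}{\underline{h}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Prescribed $m$-th mean curvature in Anti-de Sitter space]{The Dirichlet problem for the prescribed $m$-th mean curvature in Anti-de Sitter space}
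\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the Dirichlet problem for spacelike hypersurfaces of prescribed $m$-th mean curvature in Anti-de Sitter space, for all $2\leq m\leq n$ and on arbitrary smooth bounded domains. A solution exists if and only if a subsolution does. This holds for every positive curvature function when the past inner null second fundamental form of the boundary is strictly $(m-1)$-convex, and the corresponding weak convexity is necessary. The same results hold in Minkowski space.
\end{abstract}
\maketitle

\section{Introduction}
We work in the Poincar\'e model of Anti-de Sitter geometry. If $B^n$ is the unit ball of $\R^n$, this is $\AdS=B^n\times\R$ with the metric
$$g=\langle\cdot,\cdot\rangle=\mu^2(g_S-dt^2),\qquad g_S=\frac{4|dx|^2}{(1+|x|^2)^2},\qquad \mu=\frac{1+|x|^2}{1-|x|^2},$$
of constant curvature $-1$. Here $(B^n,g_S)$ is an open hemisphere, with connection $\nabla^S$ and distance $d_S$, and $g_H=\mu^2g_S$ is the hyperbolic metric.

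A function $u$ is \emph{spacelike} if $|\nabla^Su|<1$. Set
$$\gamma_u=g_S-du\otimes du,\qquad w_u=\sqrt{1-|\nabla^Su|^2},\qquad Q[u]=\nabla^Sdu+d(\log\mu)(\nabla^Su)\,\gamma_u.$$
The graph of a spacelike function has induced metric $\mu^2\gamma_u$. Its future unit normal and its second fundamental form are \cite[Appendix A]{Bay2}
\begin{equation}\label{graph}
N=\frac{\nabla^Su+\partial_t}{\mu w_u},\qquad h=\frac{\mu}{w_u}\,Q[u].
\end{equation}
Let $\lambda=(\lambda_1,\ldots,\lambda_n)$ be the principal curvatures, $\sigma_k$ the elementary symmetric functions and $\Gamma_k=\{\sigma_1>0,\ldots,\sigma_k>0\}$. A symmetric bilinear form is said to lie in $\Gamma_k$ if its eigenvalues do; we write $\Gamma_k(\gamma)$ when the metric $\gamma$ has to be specified. The $m$-th mean curvature of the graph is $\Hm[u]=\binom nm^{-1}\sigma_m(\lambda)$. Prescribing $\mathcal H_2$ amounts to prescribing the scalar curvature.

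Throughout the paper $2\leq m\leq n$, $\alpha\in(0,1)$, and
\begin{itemize}
\item $\Omega$ is a domain with compact closure in $B^n$ and $\partial\Omega\in C^{4,\alpha}$;
\item $\varphi\in C^{4,\alpha}(\overline\Omega)$ is spacelike on $\overline\Omega$, and $H\in C^{2,\alpha}(\overline\Omega)$ is positive on $\overline\Omega$.
\end{itemize}
A function $u\in C^2(\overline\Omega)$ is \emph{admissible} if it is spacelike and $\lambda\in\Gamma_m$ at every point of $\overline\Omega$. We look for admissible solutions of
\begin{equation}\label{DP}
\Hm[u]=H\ \mbox{ in }\Omega,\qquad u=\varphi\ \mbox{ on }\partial\Omega.
\end{equation}
A \emph{subsolution} is an admissible $\ub\in C^{2,\alpha}(\overline\Omega)$ with $\Hm[\ub]\geq H$ in $\Omega$ and $\ub=\varphi$ on $\partial\Omega$.

Let $\Sigma$ be the graph of $\varphi_{|\partial\Omega}$, and $II$ its vector-valued second fundamental form in $\AdS$. Bayard \cite[Theorem 1.2]{Bay2} solved (\ref{DP}) for $m=2$, assuming that $\Omega$ is strictly $g_S$-convex and contains $0$, and that
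\begin{itemize}
\item[(H1)] the graph of $\varphi$ is strictly convex;
\item[(H2)] $\langle II,\eta\rangle$ is positive definite for all inward spacelike normals $\eta$ of $\Sigma$.
\end{itemize}
We treat every $m$, and replace these four hypotheses by one condition on $\Sigma$. At each point of $\Sigma$ there is exactly one null normal vector $\ell$ which points into $\Omega\times\R$ and satisfies $dt(\ell)=-1$. The \emph{past inner null second fundamental form} of $\Sigma$ is
$$\chi=\langle II,\ell\rangle.$$
Its $n-1$ eigenvalues are taken with respect to the metric of $\Sigma$. It gives an obstruction to solvability.

\begin{prop}\label{necessary}
If $\chi\notin\overline{\Gamma}_{m-1}$ at some point of $\Sigma$, then (\ref{DP}) has no admissible solution when $\min H$ is large enough.
\end{prop}

Our main result is the following.

\begin{thm}\label{main}
Let $2\leq m\leq n$.
\begin{enumerate}
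\item[(a)] Problem (\ref{DP}) has an admissible solution $u\in C^{4,\alpha}(\overline\Omega)$ if and only if it has a subsolution. The admissible solution is unique.
\item[(b)] If $\chi\in\Gamma_{m-1}$ at every point of $\Sigma$, this solution exists for every positive $H\in C^{2,\alpha}(\overline\Omega)$.
\end{enumerate}
\end{thm}

No convexity of $\Omega$ is assumed, and in (b) the function $\varphi$ is only required to be spacelike.

\begin{cor}\label{coro}
Let $2\leq m\leq n$ and let $\varphi$ be admissible. Then (\ref{DP}) has a unique admissible solution $u\in C^{4,\alpha}(\overline\Omega)$ for every $H$, in each of the following cases:
\begin{enumerate}
\item[(i)] $\partial\Omega$ has nonnegative principal curvatures for $g_S$ and for $g_H$, as happens when $\Omega$ is $g_S$-convex and contains $0$;
\item[(ii)] $\Sigma$ has nonnegative principal curvatures in the graph of $\varphi$, as happens under (H2).
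\end{enumerate}
\end{cor}

\begin{rem}
(1) Each case of the corollary contains Bayard's theorem. Thus in that theorem $m$ can be arbitrary, (H1) can be weakened to admissibility, and either (H2) or the geometric hypotheses on $\Omega$ can be dropped. The boundary regularity is written $C^{2,\alpha}$ in \cite{Bay2}; we read it as $C^{4,\alpha}$, which is what a solution in $C^{4,\alpha}(\overline\Omega)$ calls for.

(2) Proposition \ref{necessary} and Theorem \ref{main} hold in Minkowski space, as does Corollary \ref{coro} for convex domains. One replaces $(B^n,g_S,\mu)$ by $(\R^n,|dx|^2,1)$. The only change in the proofs is that the ambient curvature term in (\ref{simons}) disappears.

(3) When $\chi$ stays in $\overline\Gamma_{m-1}$ and touches its boundary, we give no criterion other than (a).
\end{rem}

Let us compare with earlier work. The case $m=1$ is due to Bartnik and Simon \cite{BaSi} in Minkowski space and to Bartnik \cite{Bar} in more general spacetimes. In Minkowski space, $m=n$ was treated by Delano\"e \cite{De} and, assuming only a subsolution, by Guan \cite{Gu}. The case $m=2$ was treated on convex domains by Bayard \cite{Bay1}, Urbas \cite{Ur} and B.~Wang \cite{Wa}. For intermediate $m$ two estimates were missing; see \cite{Bay2,GJ,Wa}. One is the double normal estimate at the boundary for non-constant data. The other is the maximum principle for the curvature. Ren and Z.~Wang \cite{RW1,RW2} obtained the latter for $m=n-1$ and $m=n-2$, and it is known for semiconvex solutions \cite{Wa}. For the closely related Euclidean equation $\sigma_m=f(X,N)$, it was recently proved by Yan \cite{Yan} for $2m\geq n$ and independently by Yang \cite{Yang} for $2m>n$. To our knowledge the range $3\leq m<n/2$ was open.

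Those proofs rest on pointwise concavity inequalities, which lose their strength when $2m<n$. Our main new ingredient is not pointwise. Before any interior curvature bound is known, we show that on balls of a controlled radius the gradient of a solution stays close to an affine subspace of dimension $m-1$ (Proposition \ref{flat}). The squared distance to that subspace is then a weight which is very convex in many directions and has a small gradient. It absorbs all the terms caused by negative principal curvatures.

Section \ref{sec nec} proves Proposition \ref{necessary}. Section \ref{sec method} reduces Theorem \ref{main}(a) to a priori estimates, which are obtained in Sections \ref{sec C1} and \ref{sec C2}. Section \ref{sec sub} constructs the subsolutions needed for Theorem \ref{main}(b). Appendix \ref{app ff} contains a formula for $\chi$ and the proof of Corollary \ref{coro}, and Appendix \ref{app alg} the algebraic facts (P1)--(P4) and the inequalities that we use.

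\section{A necessary condition on the boundary: proof of Proposition \ref{necessary}}\label{sec nec}
We use the classical comparison principle, recalled in \cite[Section 1]{Bay2}: if $u_1$ is admissible, $u_2\in C^2(\overline\Omega)$ is spacelike, $\Hm[u_1]\geq\Hm[u_2]$ in $\Omega$ and $u_1\leq u_2$ on $\partial\Omega$, then $u_1\leq u_2$ in $\Omega$.

Let $d$ be the $g_S$-distance to $\partial\Omega$ and $\nn=\nabla^Sd$ the inner normal. We can write
\begin{equation}\label{ell}
\ell=-(\nabla^S\varphi-b\,\nn+\partial_t),\qquad\mbox{where } b>0\mbox{ and }|\nabla^S\varphi-b\,\nn|=1.
\end{equation}
Suppose that $\chi\notin\overline\Gamma_{m-1}$ above $y\in\partial\Omega$, and let $u$ be admissible with boundary values $\varphi$. Then $\varphi_\nn-u_\nn<b$, and $Q[u]_{|T\partial\Omega}\in\Gamma_{m-1}(\gamma_\varphi)$ by (P2). By (\ref{bdry formula}), this restriction is an affine function of $\varphi_\nn-u_\nn$ whose value at $b$ is $\mu^{-2}\chi$. Hence there is $b'\in(0,b(y))$, independent of $u$, such that
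\begin{equation}\label{slope}
\varphi_\nn(y)-u_\nn(y)<b'.
\end{equation}
Take a cut-off function $0\leq\zeta\leq1$, equal to $1$ near $y$, on whose support $d$ is $C^2$ and $|\nabla^S\varphi-b'\nabla^Sd|<1$. Set $\overline u=\varphi-b'\zeta\,\delta(1-e^{-d/\delta})$. On that support, $\nabla^S\overline u$ is within $O(\delta)$ of the segment joining $\nabla^S\varphi$ to $\nabla^S\varphi-b'\nabla^Sd$. So we can fix $\delta>0$ for which $\overline u$ is spacelike. If $\min H\geq\max\Hm[\overline u]$, an admissible solution satisfies $u\leq\overline u$. Then $u_\nn(y)\leq\varphi_\nn(y)-b'$, which contradicts (\ref{slope}).\qed

\section{Method of resolution and the $C^0$ estimate}\label{sec method}
In Theorem \ref{main}(a), uniqueness follows from the comparison principle, and a solution is a subsolution. Conversely, let $\ub$ be a subsolution.

We may assume that $\ub\in C^{4,\alpha}(\overline\Omega)$ and $\Hm[\ub]>H$ on $\overline\Omega$. Indeed, the linearization $\mathcal L$ of $\Hm$ at $\ub$ is elliptic and has no zero order term. So $\mathcal L\zeta=1$, $\zeta_{|\partial\Omega}=0$ has a solution in $C^{2,\alpha}(\overline\Omega)$, and $\ub+\eps\zeta$ is a strict subsolution for small $\eps>0$. We approximate it in $C^2(\overline\Omega)$ by smoothing its Laplacian and solving Poisson's equation with boundary values $\varphi$.

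Consider now (\ref{DP}) with right-hand side $H_s=sH+(1-s)\Hm[\ub]$. Let $I$ be the set of $s\in[0,1]$ for which it has an admissible solution in $C^{4,\alpha}(\overline\Omega)$. Then $0\in I$, and $I$ is open by the implicit function theorem, so $[0,s_0]\subset I$ for some $s_0>0$. For $s\geq s_0$, the difference $\Hm[\ub]-H_s$ has a uniform positive lower bound. We will prove that the solutions satisfy
\begin{equation}\label{estimates}
|\nabla^Su|\leq1-\theta,\qquad |h|\leq C,
\end{equation}
with $\theta>0$ and $C$ independent of $s\geq s_0$. The $C^0$ estimate is immediate, since comparison and $|\nabla^S(u-\ub)|\leq2$ give
\begin{equation}\label{C0}
0\leq u-\ub\leq2d.
\end{equation}
By (\ref{estimates}), $\lambda$ stays in a compact subset of $\Gamma_m$. The equation $\Hm^{1/m}[u]=H_s^{1/m}$ is then uniformly elliptic and concave. The Evans--Krylov estimates up to the boundary and the Schauder estimates \cite[Chapters 6 and 17]{GT} bound $u$ in $C^{4,\alpha}(\overline\Omega)$. Hence $I$ is closed and $1\in I$.

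It remains to prove (\ref{estimates}). From now on we write $H$ for $H_s$. A constant is \emph{controlled} if it depends only on $n$, $m$, $\Omega$, $\ub$, a bound for $\|H\|_{C^2}$, and positive lower bounds for $H$ and $\Hm[\ub]-H$. The letters $c,C$ denote positive controlled constants.

\section{The $C^1$ estimate}\label{sec C1}
\subsection{Notation}
Let $M$ be the graph of $u$, which we often identify with $\overline\Omega$, and let $\eta$ be its inner unit conormal along $\Sigma=\partial M$. The connections of $M$ and $\AdS$ are related by $\tn_XY=\nabla_XY+h(X,Y)N$. In particular
\begin{equation}\label{hprime}
h':=h_{|T\Sigma}=-\langle II,N\rangle.
\end{equation}
The equation reads $\sigma_m(\lambda)=f$ with $f=\binom nmH$. Indices on functions and on $h$ refer to covariant derivatives on $M$ in an orthonormal basis $(e_i)$ of principal directions. Writing $(\lambda|i)$ for $\lambda$ without its $i$-th entry, we set
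$$F_i=\sigma_{m-1}(\lambda|i),\qquad \tau=\sum_iF_i,\qquad\Sq=\sum_iF_i\lambda_i^2,\qquad L\phi=\sum_iF_i\phi_{ii}.$$
We have $\sum_iF_i\lambda_i=mf$, $\sum_iF_ih_{iij}=f_j$, and $\tau\geq c$ by (P3). The tensor $h_{ijk}$ is symmetric by the Codazzi equation. For a vector field $Z$ of $\AdS$, differentiating twice gives
\begin{align}
\langle Z,N\rangle_i&=\lambda_i\langle Z,e_i\rangle+\langle\tn_{e_i}Z,N\rangle,\label{Z1}\\
L\langle Z,N\rangle&=\Sq\langle Z,N\rangle+\langle Z,\nabla f\rangle+mf\langle\tn_NZ,N\rangle\label{Z2}\\
&\quad+\sum_iF_i\Big(2\lambda_i\langle\tn_{e_i}Z,e_i\rangle+\langle\tn^2_{e_i,e_i}Z,N\rangle\Big).\nonumber
\end{align}

The level sets of $v=t-\ub(x)$ are the vertical translates of the graph of $\ub$. Their future unit normal is $\Nb=-a\tn v$ with $a=\mu/w_{\ub}$, and their second fundamental form $\hb$ is the restriction of $-a\tn^2v$ to $\Nb^\perp$. On $M$ we have $v=u-\ub$, and we set $\nu=-\langle\Nb,N\rangle\geq1$. Then
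\begin{equation}\label{v}
av_i=-\langle\Nb,e_i\rangle,\qquad a^2|\nabla v|^2=\nu^2-1,\qquad Lv=\frac{mf\nu}{a}+\sum_iF_i\tn^2v(e_i,e_i).
\end{equation}

\subsection{The gradient estimate}
The first estimate in (\ref{estimates}) is equivalent to the next one.
\begin{prop}
We have $\nu\leq C$ on $M$.
\end{prop}
The proof adapts the argument of Bartnik \cite{Bar} for $m=1$, which needs no upper barrier. As in \cite{Bay1,Ge}, the required ellipticity comes from a negative principal curvature.

\begin{proof}
Consider a maximum point of $\log\nu+e^{Kv}$. Here $K\geq1$ will be chosen large, and until then the constants are independent of $K$. By (\ref{C0}) it suffices to bound $\nu$ at that point, so we assume that $\nu\geq2$ there. For the Riemannian metric $g+2\langle\Nb,\cdot\rangle^2$, the length of $N$ is at most $2\nu$, and that of $e_i$ is at most $2E_i$, where $E_i^2=1+a^2v_i^2\leq\nu^2$.

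Suppose that the point lies on $\Sigma$. By (\ref{C0}), $\nabla v=v_\eta\eta$ with $av_\eta=\sqrt{\nu^2-1}$. Since $\sigma_1>0$, (\ref{hprime}) gives $h(\eta,\eta)>-\tr h'\geq-C\nu$. By (\ref{Z1}),
$$\nu_\eta\geq av_\eta h(\eta,\eta)-C\nu^2\geq-C\nu^2.$$
Thus $0\geq\nu_\eta/\nu+Kv_\eta\geq(cK-C)\nu$, which is impossible for $K$ large.

So the point is interior. Put $\kappa=Ke^{Kv}\geq K$. Then $\nu_i=-\kappa\nu v_i$, and (\ref{Z1}) gives
\begin{equation}\label{crit1}
\Big|\frac{a\lambda_iv_i}{\nu}+\kappa v_i\Big|\leq CE_i.
\end{equation}
It follows that
$$\lambda_i^2\geq\frac{\lambda_i^2E_i^2}{\nu^2}\geq\frac{\lambda_i^2}{\nu^2}+\kappa^2v_i^2-C\kappa E_i^2,\qquad \frac{|\lambda_i|E_i^2}{\nu}\leq\frac{|\lambda_i|}{\nu}+C\kappa E_i^2.$$
We insert this in (\ref{Z2}), with $Z=-\Nb$ and $|\langle\Nb,\nabla f\rangle|\leq C\nu^2$:
$$\frac{L\nu}{\nu}\geq\sum_iF_i\Big(\lambda_i^2-C\frac{|\lambda_i|E_i^2}{\nu}-CE_i^2\Big)-C\nu\geq\sum_iF_i\big(\kappa^2v_i^2-C\kappa E_i^2\big)-C\nu.$$
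By (\ref{v}), $Lv\geq c\nu-C\sum_iF_iE_i^2$. Therefore
$$0\geq L(\log\nu+e^{Kv})\geq\kappa(K-C)\sum_iF_iv_i^2-C\kappa\tau+(c\kappa-C)\nu,$$
and $\sum_iF_iv_i^2\leq C\tau$ for $K$ large. Some index $i$ satisfies $v_i^2\geq c\nu^2\geq cE_i^2$. For $K$ large, (\ref{crit1}) forces $\lambda_i<0$, so $F_i\geq\tau/n$ by (P3). Hence $\nu\leq C$.
\end{proof}

\section{The $C^2$ estimate}\label{sec C2}
The metrics $g_{|TM}$, $\gamma_u$ and $|dx|^2$ are now uniformly equivalent. In this section $D$, $|x-y|$ and the balls $B_r$ are Euclidean. Using the coordinates $(x,t)$, we also regard $N$ and the $e_i$ as bounded vectors of $\R^{n+1}$. The Gauss, Weingarten and Codazzi equations give, componentwise,
\begin{equation}\label{LN}
|Lx|\leq C\tau,\qquad N_i=\lambda_ie_i+O(1),\qquad LN=\Sq N+O\Big(\tau+\sum_iF_i|\lambda_i|\Big),
\end{equation}
where the errors come from $\nabla f$ and the Christoffel symbols of $g$. Note that $\sum_iF_i|\lambda_i|\leq\sqrt{\tau\Sq}$.

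\subsection{Barriers}
Building barriers from a subsolution is an idea of Guan and Spruck; see \cite{Gu}. Here we must allow for the fact that $\hb$ and $h$ are admissible for different metrics.

\begin{lem}\label{barrier}
For suitable controlled constants $K$ and $C_1$, the function $\psi=C_1(1-e^{-Kv})$ satisfies $L\psi\leq-\tau$, $0\leq\psi\leq Cd$ and $|\nabla\psi|\leq C$.
\end{lem}
\begin{proof}
The map $PX=X+\frac{\langle X,\Nb\rangle}{1+\nu}(N+\Nb)$ is an isometry of $TM$ onto $\Nb^\perp$, and $Pe_i-e_i=O(|v_i|)$. Choose a controlled $\eps>0$ such that $\hb-3\eps g\in\Gamma_m$ and $\sigma_m(\hb-3\eps g)\geq f$. By (\ref{garding}), $\sum_iF_i\hb(Pe_i,Pe_i)\geq3\eps\tau+mf$. With (\ref{v}) we get
$$-aLv\geq3\eps\tau-C\sum_iF_i|v_i|-mf(\nu-1)\geq2\eps\tau-C\sum_iF_iv_i^2-C|\nabla v|^2.$$
Applied to $\eps g+K'dv\otimes dv$, (\ref{garding}) also gives $\eps\tau+K'\sum_iF_iv_i^2\geq c(K'|\nabla v|^2)^{1/m}$. As $|\nabla v|$ is bounded, this is at least $C|\nabla v|^2$ for $K'$ large. So $Lv-K\sum_iF_iv_i^2\leq-c\tau$ for $K$ large, and the lemma follows from (\ref{C0}).
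\end{proof}

All our boundary estimates come from the next lemma. It relies on the favourable sign that the term $\Sq\langle Z,N\rangle$ of (\ref{Z2}) has in Lorentzian signature.

\begin{lem}\label{killing}
Let $y\in\Sigma$ and $X\in T_y\Sigma$ with $|X|\leq1$. Let $W$ be a normal field of $\Sigma$, with controlled $C^2$ norm on a neighbourhood of $y$ of controlled size. Assume that $\langle W,N\rangle\leq0$ there, with equality at $y$. Then there is a Killing field $Z$, with controlled derivatives, such that
$$Z(y)=X+W(y)\qquad\mbox{and}\qquad\langle Z,N\rangle\leq C|x-y|\ \mbox{ on }M.$$
Moreover $h(X+W(y),\eta)\leq C$ at $y$.
\end{lem}
\begin{proof}
Since $g$ has constant curvature, the value of a Killing field at $y$ and its skew-symmetric derivative at $y$ can be prescribed freely. In particular, so can the normal part of $\tn_YZ$ for $Y\in T_y\Sigma$. We choose $Z$ with $Z(y)=X+W(y)$, and such that its normal component along $\Sigma$ agrees with $W$ to first order at $y$. As $N$ is bounded and normal to $\Sigma$, the function $\phi=\langle Z,N\rangle$ satisfies $\phi\leq C_2|x-y|^2$ near $y$ in $\Sigma$. Enlarging $C_2$, this holds on all of $\Sigma$.

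Since $\tn Z$ is skew, (\ref{Z2}) gives $L\phi\geq\Sq\phi-C\tau$. Suppose that $\phi-C_2|x-y|^2-C_3\psi$ has a positive maximum. It is attained at an interior point, where $\phi>0$. There $L$ of this function is at least $(C_3-C)\tau$, which is absurd for $C_3$ large. Hence $\phi\leq C_2|x-y|^2+C_3\psi\leq C|x-y|$. Since $\phi(y)=0$, we get $\phi_\eta(y)\leq C$, and (\ref{Z1}) gives the last assertion.
\end{proof}

Taking $W=0$ and both signs of $X$, we obtain for all unit $X\in T_y\Sigma$ and all $x\in\overline\Omega$
\begin{equation}\label{mixed}
|h(X,\eta)|\leq C,\qquad \operatorname{dist}\big(N(x),(T_y\Sigma)^\perp\big)\leq C|x-y|.
\end{equation}
In the second inequality, the normal plane $(T_y\Sigma)^\perp$ is viewed as a $2$-dimensional subspace of $\R^{n+1}$.

\subsection{The Gauss map at small scales}
This is the key step.

\begin{prop}\label{flat}
For every $\eps_0>0$ there is $r_*>0$, depending only on $\eps_0$ and controlled constants, with the following property. For each $x_0\in\overline\Omega$, there is a linear subspace $V\subset\R^{n+1}$ of dimension at most $m$ such that $\operatorname{dist}(N,V)\leq\eps_0$ on $B_{r_*}(x_0)\cap\overline\Omega$.
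\end{prop}

In the interior we use very little of the equation. Since $Q[u]=D^2u+O(1)$, $h\in\Gamma_m$ and $\sigma_m(h)\leq C$, there is a controlled $C_0$ with
\begin{equation}\label{structure}
D^2u+C_0\gamma_u\in\Gamma_m(\gamma_u),\qquad D^2u-C_0\gamma_u\notin\Gamma_m(\gamma_u).
\end{equation}
For $B_{3r}(x_0)\subset\Omega$ and $q\in\R^n$ we set
$$u_r(z)=\frac{u(x_0+rz)-u(x_0)}{r},\qquad G_q(r)=\sup_{B_r(x_0)}|Du-q|.$$
The next lemma says that either $u-q\cdot x$ increases at almost its maximal rate in some direction, or its Lipschitz constant drops on a smaller ball. It is proved by doubling the variables, in the manner of Ishii and Lions \cite{IL}.

\begin{lem}\label{drop}
Let $\delta\in(0,1)$ and $R\geq1$. There is $\eps\in(0,1)$, depending only on $\delta$, $R$ and controlled constants, such that the following holds for $|q|\leq R$ and $r\leq\eps$. If
\begin{equation}\label{alt}
u_r(z)-q\cdot z\leq G_q(3r)-\delta\quad\mbox{ for all }|z|=1,
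\end{equation}
then $G_q(\eps r)\leq G_q(3r)-\eps$.
\end{lem}
\begin{proof}
The function $w(z)=u_r(z)-q\cdot z$ is $G$-Lipschitz on $B_3$, where $G=G_q(3r)\leq G_0:=R+2$. Let $s=\delta/(8G_0)$. We will choose $K\geq1$ large, and then $\eps\leq s$ with $\eps Ke^K\leq\delta/2$. In this proof $c$ and $C$ may depend on $\delta$ and $R$, but not on $K$ or $\eps$.

Fix $|x_1|\leq s$. On the set $\{|x-x_1|\leq s,\ |y-x|\leq1\}$ consider
$$\Theta(x,y)=w(y)-w(x)-G|y-x|+\eps(e^{K\rho}-1),\qquad\rho=|y-x|-\frac{|x-x_1|^2}{s^2}.$$
It suffices to show that $\Theta\leq0$: taking $x=x_1$ and $y\to x_1$ then gives $|Dw(x_1)|\leq G-\eps K$.

Suppose that $\Theta$ has a positive maximum at $(x,y)$. Then $\rho>0$, so
$$y\neq x\qquad\mbox{and}\qquad|x-x_1|<s|y-x|^{1/2}\leq s.$$
If $|y-x|=1$, then (\ref{alt}) gives $w(y)-w(x)\leq w(y-x)+2G|x|\leq G-\delta/2$, so that $\Theta\leq0$. The maximum is therefore interior. Put $e=(y-x)/|y-x|$ and $\kappa=\eps Ke^{K\rho}$, and note that $r\leq\kappa\leq1$. The first order conditions give
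\begin{equation}\label{first}
|Dw(x)-Dw(y)|=2\kappa s^{-2}|x-x_1|\leq C\kappa|y-x|^{1/2}.
\end{equation}
For a variation $(\xi,\xi')$ of $(x,y)$, the second order condition gives
\begin{equation}\label{second}
D^2w(y)(\xi',\xi')-D^2w(x)(\xi,\xi)\leq G\frac{|(\xi'-\xi)^\perp|^2}{|y-x|}+C\kappa|\xi|^2-K\kappa\,d\rho(\xi,\xi')^2,
\end{equation}
where $\perp$ is the Euclidean projection orthogonal to $e$.

Let $\gamma_x,\gamma_y$ be the values of $\gamma_u$ at $x_0+rx$ and $x_0+ry$. By (\ref{structure}), the form $Y=D^2w(y)+C_0r\gamma_y$ lies in $\Gamma_m(\gamma_y)$. Taking $(\xi,\xi')=(0,e)$ in (\ref{second}), we get $Y(e,e)\leq-cK\kappa\,\gamma_y(e,e)$ for $K$ large. Let $\pi$ be the $\gamma_y$-orthogonal projection with kernel $\R e$. By Lemma \ref{alg}(d),
\begin{equation}\label{gain}
Y(\pi\,\cdot,\pi\,\cdot)-cK\kappa\,\gamma_y\in\Gamma_m(\gamma_y).
\end{equation}
The matrix $T=\gamma_x^{-1/2}\gamma_y^{1/2}$ is an isometry from $\gamma_y$ to $\gamma_x$. By (\ref{first}) and $r\leq\kappa$, we have $\|T-I\|\leq C\kappa|y-x|^{1/2}$. Now take $(\xi,\xi')=(T\zeta,\pi\zeta)$ in (\ref{second}), with $\zeta\in\R^n$ arbitrary. Since $(\xi'-\xi)^\perp=(\zeta-T\zeta)^\perp$, we obtain
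$$D^2w(x)(T\zeta,T\zeta)\geq Y(\pi\zeta,\pi\zeta)-C\kappa\,\gamma_y(\zeta,\zeta).$$
With (\ref{gain}), this gives $D^2w(x)-(cK-C)\kappa\,\gamma_x\in\Gamma_m(\gamma_x)$. If $cK-C\geq C_0$, then $D^2w(x)-C_0r\gamma_x\in\Gamma_m(\gamma_x)$, contrary to (\ref{structure}).
\end{proof}

\begin{proof}[Proof of Proposition \ref{flat}]
If $d(x_0)\leq c\eps_0$, the result follows from (\ref{mixed}), because $m\geq2$. Assume that $d(x_0)>c\eps_0$. The vector $N$ is a bounded multiple of $(\frac14(1+|x|^2)^2Du,1)$. So it suffices to find a ball around $x_0$, with radius bounded below, on which $Du$ is within $\eps_1=c\eps_0$ of an affine subspace of dimension at most $m-1$.

\emph{Step 1: choice of a scale.} Let $\delta>0$ be small, to be fixed in terms of $\eps_1$. Put $R=\delta^{-2}$ and let $\eps$ be given by Lemma \ref{drop}. Let $\mathcal E$ be a finite $\delta$-dense subset of the unit sphere. Consider the radii $r_j=r_0(\eps/3)^j$, where $r_0=\min(\eps,\delta,c'\eps_0)$ and $c'$ ensures that $B_{3r_0}(x_0)\subset\Omega$. Whenever (\ref{alt}) holds for $r_j$, we have $G_q(3r_{j+1})\leq G_q(3r_j)-\eps$. For a given $q$ this happens at most $(R+2)/\eps$ times. So there is $j\leq|\mathcal E|(R+2)/\eps$ such that, for $r=r_j$, (\ref{alt}) fails for all $q=-Re$ with $e\in\mathcal E$.

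\emph{Step 2: at this scale $u$ is almost a support function.} Let $\mathcal C$ be the convex hull of $Du(B_{3r}(x_0))$. For each $e\in\mathcal E$ there is a unit vector $z$ with
$$u_r(z)+Re\cdot z\geq|p+Re|-\delta\geq R+p\cdot e-\delta\quad\mbox{ for all }p\in\mathcal C.$$
Hence $R(1-e\cdot z)\leq C$, that is $|z-e|\leq C\delta$. Also $u_r(z)\geq p\cdot e-\delta$. Since $u_r$ is Lipschitz and $\mathcal E$ is $\delta$-dense,
\begin{equation}\label{support}
u_r(z)\geq p\cdot z-C_4\delta\quad\mbox{ for all }|z|=1\mbox{ and all }p\in\mathcal C,
\end{equation}
with $C_4$ independent of $\delta$.

\emph{Step 3: $\mathcal C$ is thin.} Suppose that $\mathcal C$ is not within $\eps_1$ of any affine subspace of dimension at most $m-1$. Then we can pick $m+1$ points of $\mathcal C$, each at distance at least $\eps_1$ from the affine span of the previous ones. Their simplex has bounded diameter and $m$-volume at least $\eps_1^m/m!$. So it contains an $m$-dimensional disc of radius $\eps_2=c\eps_1^m$. Let $p_0$ be the centre of this disc and $\Pi$ the orthogonal projection onto its direction. By (\ref{support}), the function
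$$u_r(z)-p_0\cdot z-\eps_2|\Pi z|^2+2C_4\delta|z|^2$$
is positive on the unit sphere. It vanishes at $0$, so it has an interior minimum in $B_1$, where $D^2u_r\geq2\eps_2\Pi-4C_4\delta I$. Relative to $\gamma_u$, the nonnegative form $\Pi$ has $m$ eigenvalues bounded below, so $\Pi-c\gamma_u\in\Gamma_m(\gamma_u)$. If $\delta/\eps_2$ is small enough, we get $D^2u_r-C_0r\gamma_u\in\Gamma_m(\gamma_u)$, since $r\leq\delta$. This contradicts (\ref{structure}).
\end{proof}

\subsection{Reduction to the $C^2$ estimate on the boundary}
Order the principal curvatures so that $\lambda_1\geq\cdots\geq\lambda_n$, and put $\lambda_-=\max(0,-\lambda_n)$. We first turn Proposition \ref{flat} into a weight.

\begin{lem}\label{weight}
For every $B\geq1$ there is $\Phi\in C^2(M)$ with $0\leq\Phi\leq1$ and
$$|\Phi_i|\leq C|\lambda_i|+C_B,\qquad L\Phi\geq cB\,\tau\lambda_-^2-\Sq-C_B\tau.$$
Here $c$ and $C$ do not depend on $B$, and $C_B$ depends only on $B$ and controlled constants.
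\end{lem}
\begin{proof}
Apply Proposition \ref{flat} with $\eps_0=1/B$. Take a finite partition of unity $\zeta_k(x)$ on $\overline\Omega$ subordinate to balls of radius $r_*$. Let $V_k$ be the corresponding subspaces, and $\Pi_k$ the Euclidean orthogonal projection of $\R^{n+1}$ with kernel $V_k$. Set
$$\Phi=B\sum_k\zeta_k|\Pi_kN|^2.$$
Since $B|\Pi_kN|\leq1$ on the support of $\zeta_k$, the bounds on $\Phi$ and $\Phi_i$ follow from (\ref{LN}). The term $\Sq N$ of $LN$ contributes $2\Sq\Phi\geq0$ to $L\Phi$. So (\ref{LN}) also gives
$$L\Phi\geq2B\sum_k\zeta_k\sum_iF_i\lambda_i^2|\Pi_ke_i|^2-C_B\big(\tau+\sqrt{\tau\Sq}\big).$$
If $\lambda_-=0$ we are done. Otherwise $n>m$, and Lemma \ref{alg}(a) gives $F_i\lambda_i^2\geq c\tau\lambda_-^2$ for the $m+1$ indices $i\in J=\{1,\ldots,m,n\}$. Since $\dim V_k\leq m$, the span of these $e_i$ contains a $g$-unit vector fixed by $\Pi_k$. Hence $\sum_{i\in J}|\Pi_ke_i|^2\geq c$, and the lemma follows.
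\end{proof}

\begin{prop}\label{global}
We have $\max_M|h|\leq C(1+\max_\Sigma|h|)$.
\end{prop}
\begin{proof}
Let $N^t=dt(N)$. It lies between two positive controlled constants, and $LN^t\geq c\Sq-C\tau$ by (\ref{LN}). Consider a maximum point of
$$\log\lambda_1+AN^t+\Phi-\beta\psi,$$
with $\psi$ from Lemma \ref{barrier} and $\Phi$ from Lemma \ref{weight}. The constants $A,B,\beta\geq1$ will be chosen in this order, and $c,C$ do not depend on them. As $|h|\leq C\lambda_1$, it suffices to rule out an interior maximum at which $\lambda_1$ is large in terms of $A$, $B$ and $\beta$.

Define $\phi$ by requiring that $\log\phi+AN^t+\Phi-\beta\psi$ be identically equal to the maximum. Then $\phi\geq\lambda_1$, with equality at our point. Let $l$ be the multiplicity of $\lambda_1$ there. By \cite[Lemma 5]{BCD}, applied to $-h$, we have at this point
$$h_{jki}=\phi_i\delta_{jk}\quad(j,k\leq l),\qquad\phi_{ii}\geq h_{11ii}+2\sum_{j>l}\frac{h_{1ji}^2}{\lambda_1-\lambda_j}.$$
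Put $b_i=h_{11i}/\lambda_1=(\log\phi)_i$. By the Codazzi equation, $b_i=0$ for $2\leq i\leq l$. By the definition of $\phi$, $|b_i|\leq CA|\lambda_i|+C(A,B,\beta)$. Since $\lambda_1$ is large,
\begin{equation}\label{crit2}
|b_i|\leq CA|\lambda_i|\qquad\mbox{whenever }|\lambda_i|\geq\lambda_1.
\end{equation}
The Ricci identity and the Gauss equation give
\begin{equation}\label{simons}
h_{11ii}=h_{ii11}-(1+\lambda_1\lambda_i)(\lambda_1-\lambda_i).
\end{equation}
With $\xi_i=h_{ii1}$, the equation differentiated twice reads
$$\sum_iF_ih_{ii11}=f_{11}-D^2\sigma_m(\xi,\xi)+\sum_{i\neq j}\sigma_{m-2}(\lambda|ij)h_{ij1}^2,$$
where $|f_{11}|\leq C\lambda_1$. In the last sum and in the lower bound for $\phi_{ii}$, all terms containing a square are nonnegative, and we keep only those in $h_{11j}^2$ with $j>l$. Using $(\lambda_1-\lambda_j)\sigma_{m-2}(\lambda|1j)=F_j-F_1$, we arrive at
\begin{equation}\label{Llog}
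L\log\phi\geq-mf\lambda_1-C\tau+\mathcal Q+\sum_{j>l}\frac{\lambda_1+\lambda_j}{\lambda_1-\lambda_j}F_jb_j^2,\qquad\mathcal Q=-\frac{D^2\sigma_m(\xi,\xi)}{\lambda_1}-F_1b_1^2.
\end{equation}
A term of the sum can be negative only if $\lambda_j<-\lambda_1$. By (\ref{crit2}), it is then at least $-CA^2\tau\lambda_-^2$.

We turn to $\mathcal Q$. Lemma \ref{alg}(b) and (\ref{crit2}) give
$$F_1b_1^2\leq\Big(1+\frac1{2m}\Big)\frac{fb_1^2}{\lambda_1}+CA^2\tau\lambda_-^2.$$
Since $\xi_1=\lambda_1b_1$ and $\sum_iF_i\xi_i=f_1$ is bounded, Lemma \ref{alg}(c) then yields
$$\mathcal Q\geq\left[\frac{1+\frac1m}{(1+2n\lambda_m/\lambda_1)^2}-1-\frac1{2m}\right]\frac{fb_1^2}{\lambda_1}-C-CA^2\tau\lambda_-^2.$$
The bracket is nonnegative if $\lambda_m\leq c\lambda_1$ with $c=c(n,m)$ small. Otherwise $\tau\geq\lambda_1\cdots\lambda_{m-1}\geq c\lambda_1$ by (P3), and $fb_1^2/\lambda_1\leq CA^2\lambda_1\leq CA^2\tau$. In both cases $\mathcal Q\geq-CA^2\tau(1+\lambda_-^2)$.

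Finally, $mf\lambda_1\leq nF_1\lambda_1^2\leq n\Sq$ by (P3). Adding the estimates, we obtain
\begin{align*}
0&=L(\log\phi+AN^t+\Phi-\beta\psi)\\
&\geq(cA-n-1)\,\Sq+(cB-CA^2)\,\tau\lambda_-^2+(\beta-C_B-CA^2)\,\tau.
\end{align*}
We choose $A$, then $B$, then $\beta$, so that the three coefficients are positive. This is a contradiction.
\end{proof}

\subsection{The $C^2$ estimate on the boundary}
The tangential part $h'$ is bounded by (\ref{hprime}), and the mixed part by (\ref{mixed}). Moreover $h(\eta,\eta)>-\tr h'\geq-C$. Expanding $\sigma_m$ gives
$$f=h(\eta,\eta)\,\sigma_{m-1}(h')+O(1).$$
So it remains to show that $h'$ stays in a controlled compact subset of $\Gamma_{m-1}$. Following Trudinger \cite{Tr}, we work at the point where $h'$ is closest to the boundary of the cone.

For a symmetric matrix $Y$ of size $n-1$, let $\omega(Y)=\sup\{s:\ Y-sI\in\Gamma_{m-1}\}$. This function is concave, monotone, positively homogeneous and invariant under rotations. By (P2), $\omega(h')>0$ on $\Sigma$, and $\omega(\hb')\geq c_0>0$, where $\hb'=-\langle II,\Nb\rangle$. Let $\omega_0$ be the minimum of $\omega(h')/\nu$ on $\Sigma$, attained at $y$. We must bound $\omega_0$ from below, and may assume that $\omega_0\leq c_0/2$.

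Fix an orthonormal frame of $T\Sigma$ near $y$, with controlled $C^2$ norm. By concavity and homogeneity, there is a constant matrix $E\geq0$ of trace $1$ such that $\tr(EY)\geq\omega(Y)$ for all $Y$, with equality for $Y=h'(y)$. The normal field $W=\tr(E\,II)-\omega_0\Nb$ has controlled $C^2$ norm. By (\ref{hprime}),
$$\langle W,N\rangle=-\tr(Eh')+\omega_0\nu\leq0,$$
with equality at $y$. Hence $W(y)=k\eta$ for some $k\in\R$, and Lemma \ref{killing} with $X=0$ gives $k\,h(\eta,\eta)\leq C$ at $y$. On the other hand, at $y$,
$$k\,av_\eta=-\langle W,\Nb\rangle=\tr(E\hb')-\omega_0\geq c_0/2,\qquad 0\leq av_\eta\leq C.$$
So $k\geq c$, and $h(y)$ is bounded. Since $\sigma_m(h)=f\geq c$, it follows that $h(y)-cg\in\Gamma_m$. By (P2), $\omega(h'(y))\geq c$, and therefore $\omega_0\geq c$.

Thus $|h|\leq C$ on $\Sigma$. With Proposition \ref{global}, this proves (\ref{estimates}) and Theorem \ref{main}(a).\qed

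\section{Construction of subsolutions: proof of Theorem \ref{main}(b)}\label{sec sub}
Assume that $\chi\in\Gamma_{m-1}$ on $\Sigma$. We tilt the past inner null hypersurface of $\Sigma$ to make it spacelike, and then smooth its corners. In this section a $C^2$ function is called \emph{strict} at a point if it is admissible there and $\Hm>H$ there. This is an open condition on the $2$-jet.

\subsection{The null hypersurface}
Extend $\varphi$ to a neighbourhood $\Omega'$ of $\overline\Omega$, with $|\nabla^S\varphi|\leq1-\theta_0$ and $\theta_0>0$. For $x\in\overline\Omega$ set
$$U(x)=\sup\big(\varphi(y)-\mbox{length}_{g_S}(\sigma)\big),$$
over the paths $\sigma$ in $\Omega'$ from a point $y\in\partial\Omega$ to $x$. Discarding the part of a path before its last point on $\partial\Omega$ increases this quantity, strictly if that part has positive length. So $U$ is Lipschitz and equals $\varphi$ on $\partial\Omega$. For $x\in\Omega$, the supremum is attained by a unit speed geodesic $\sigma:[0,l]\to\overline\Omega$ with $\sigma(0)=y$, and
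\begin{equation}\label{Usupport}
U(x')\geq\varphi(y')-d_S(x',y')
\end{equation}
for all $(x',y')\in\Omega\times\partial\Omega$ within a fixed distance of $(x,y)$, with equality at $(x,y)$. Differentiating in $y'$ shows that $\sigma'(0)-\partial_t=\ell$. Note also that $\theta_0l\leq\varphi(x)-U(x)\leq2d(x)$.

\begin{lem}\label{null}
There are $d_0>0$ and a compact set $\mathcal K\subset\Gamma_{m-1}$ with the following properties.
\begin{enumerate}
\item[(i)] On $\{d\leq3d_0\}$, the function $U$ is $C^3$ and satisfies
\begin{equation}\label{nulljet}
|\nabla^SU|=1,\qquad Q[U](\nabla^SU,\cdot)=0,\qquad Q[U]_{|\ker dU}\mbox{ has eigenvalues in }\mathcal K.
\end{equation}
\item[(ii)] If $d(x)\geq d_0$, there is a function $U^x\leq U$ which equals $U$ at $x$ and satisfies (\ref{nulljet}) at $x$. It is defined on a ball of fixed radius around $x$, with a uniform $C^3$ bound.
\end{enumerate}
\end{lem}
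\begin{proof}
The geodesics issuing from $\partial\Omega$ in the directions $\ell+\partial_t$ are transverse to $\partial\Omega$, so they foliate a collar. By the bound on $l$, near $\partial\Omega$ we have $U(\sigma(s))=\varphi(\sigma(0))-s$ along them. So $U$ is $C^3$ there, and $|\nabla^SU|=1$. Differentiating this identity gives $Q[U](\nabla^SU,\cdot)=0$. On $\partial\Omega$, (\ref{bdry formula}) shows that the eigenvalues of $Q[U]$ on $\ker dU$ are those of $\chi$. Now (i) follows by continuity.

For (ii), let $\sigma$ and $y$ be as above. The function $z=1/\mu$ satisfies $(z\circ\sigma)''=-z\circ\sigma$. For $\xi\in T_xB^n$, extend its component $\xi^\perp$ orthogonal to $\sigma'$ by parallel transport. Then $J=\frac{z\circ\sigma}{z(x)}\xi^\perp$ is a Jacobi field. Let $\xi_0\in T_y\partial\Omega$ be the vector with $\xi_0^\perp=J(0)$. Choose a map $Y$ from a ball around $x$ to $\partial\Omega$, with uniform $C^3$ bounds, such that $Y(x)=y$ and $dY_x(\xi)=\xi_0$ for all $\xi$. Set
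$$U^x(x')=U(Y(x'))-d_S(x',Y(x')).$$
By (\ref{Usupport}), $U^x\leq U$ with equality at $x$. The function $y'\mapsto U(y')-d_S(x,y')$ has zero gradient at $y$. So $\nabla^SU^x(x)=-\sigma'(l)$, and the second variation of length gives
$$\nabla^SdU^x(\xi,\xi)=\nabla^SdU(\xi_0,\xi_0)-\big[g_S(J',J)\big]_0^l.$$
Since $g_S(J',J)=d(\log\mu)(-\sigma')|J|^2$, this means that
$$Q[U^x](\xi,\xi)=Q[U](\xi_0,\xi_0).$$
As $|\xi_0^\perp|=\frac{z(y)}{z(x)}|\xi^\perp|$, the function $U^x$ satisfies (\ref{nulljet}) at $x$, after enlarging $\mathcal K$.
\end{proof}

\subsection{Tilting}
Let $\rho=\varphi-U$ and $V=U+\eps(e^{K\rho}-1)$, and define $V^x$ from $U^x$ by the same formula. Then $V=\varphi$ on $\partial\Omega$. For $\eps$ small in terms of $K$, $V$ is an increasing function of $U$, so $V^x\leq V$ with equality at $x$.

\begin{lem}
For $K$ large and then $\eps$ small, $V$ is strict on $\{d\leq3d_0\}$, and $V^x$ is strict at $x$, uniformly for $d(x)\geq d_0$.
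\end{lem}
\begin{proof}
The computation is the same in both cases. Put $\kappa=\eps Ke^{K\rho}$. With error terms independent of $K$, we have
$$dV=dU+\kappa\,d\rho,\qquad Q[V]=Q[U]+K\kappa\,d\rho\otimes d\rho+O(\kappa).$$
Since $-2\leq d\rho(\nabla^SU)\leq-\theta_0$, we get $c\kappa\leq1-|\nabla^SV|^2\leq C\kappa$ for $\kappa$ small. Complete an orthonormal basis of $\ker dV$ to a $\gamma_V$-orthonormal basis with the vector
$$\frac{\nabla^SV}{w_V|\nabla^SV|}=\frac{\nabla^SU+O(\kappa)}{w_V}.$$
By (\ref{nulljet}), the matrix of $Q[V]$ in this basis has the following form.\begin{itemize}
\item The block on $\ker dV$ has eigenvalues within $O(K\kappa)$ of $\mathcal K$.
\item The mixed entries are $O(K\sqrt\kappa)$.
\item The last diagonal entry lies between $cK-C$ and $CK$.
\end{itemize}
Fix $K$ so large that $(\lambda',s)\in\Gamma_m$ for all $\lambda'\in\mathcal K$ and all $s\geq cK-C$. As $\eps\to0$, these matrices stay in a compact subset of $\Gamma_m$, while $w_V\to0$. By (\ref{graph}), $\Hm[V]\to\infty$ uniformly.
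\end{proof}

\subsection{Smoothing}
We use a variant of Richberg's gluing \cite{Ri}. Fix $r,\eps_1\in(0,1)$ so small that the following hold.
\begin{itemize}
\item For $d(x)\geq d_0$, the function $V^x-\eps_1|\cdot-x|^2$ is strict on $\overline B_r(x)\subset\Omega$.
\item The function $v_0=V-\eps_1\zeta(d)$ is strict on $\{d\leq3d_0\}$. Here $\zeta$ is a fixed smooth function increasing from $0$ on $[0,d_0]$ to $1$ on $[2d_0,\infty)$.
\end{itemize}
Put $\delta=\eps_1r^2/4$. Choose finitely many points $x_j$ in $\{d\geq d_0\}$, and set
$$v_j=V^{x_j}-\eps_1|\cdot-x_j|^2,\qquad O_j=B_{r/2}(x_j)\quad(j\geq1),\qquad O_0=\{d<2d_0\}.$$
By compactness, we can arrange that each point of $\overline\Omega$ lies in some $O_j$ and satisfies $v_j>V-\delta/2$. Outside $O_j$ we have $v_j\leq V-\delta$. Let $\zeta_j\geq0$ be smooth cut-off functions, equal to $1$ on $O_j$, and supported in $B_r(x_j)$ for $j\geq1$ and in $\{d<3d_0\}$ for $j=0$. Define
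$$\ub=\frac1\Lambda\log\sum_j\zeta_je^{\Lambda v_j}\in C^3(\overline\Omega).$$
Near $\partial\Omega$ we have $\ub=V$. It remains to show that $\ub$ is strict everywhere for $\Lambda$ large.

Fix a point, and let $J$ be the set of $j$ for which it lies in $O_j$. The other terms change the $2$-jet of $\ub$ by $O(\Lambda^2e^{-\Lambda\delta/2})$. Up to exponentially small errors, we therefore have
$$d\ub=\sum_{j\in J}t_j\,dv_j,\qquad\nabla^Sd\ub=\sum_{j\in J}t_j\big(\nabla^Sdv_j+\Lambda\,\pi_j\otimes\pi_j\big),$$
where $t_j\geq0$, $\sum t_j=1$ and $\pi_j=dv_j-d\ub$. In particular $\ub$ is uniformly spacelike. Since $d(\log\mu)$ is linear,
$$Q[\ub]=\sum_{j\in J}t_j\Big(Q[v_j]+d(\log\mu)(\nabla^Sv_j)(\gamma_{\ub}-\gamma_{v_j})+\Lambda\,\pi_j\otimes\pi_j\Big)+o(1).$$
Now $|(\gamma_{\ub}-\gamma_{v_j})(X,X)|\leq2|\pi_j(X)||X|$. So, uniformly as $\Lambda\to\infty$,
$$Q[\ub]\geq\sum_{j\in J}t_jY_j,\qquad Y_j=Q[v_j]-o(1)g_S+\frac\Lambda2\pi_j\otimes\pi_j.$$
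By (P1), the set $\mathcal A=\{Y\in\Gamma_m(\gamma_{\ub}):\ \sigma_m(Y)>\binom nm(\mu w_{\ub})^mH\}$ is convex and stable under the addition of nonnegative forms. It is thus enough to show that each $Y_j$ belongs to $\mathcal A$.

If $|\pi_j|$ is below a small fixed threshold, this holds by continuity, because $v_j$ is strict. Otherwise, observe that $\gamma_{\ub}=\gamma_{v_j}$ on the hyperplane $\ker\pi_j$. On it, $Q[v_j]$ lies in a fixed compact subset of $\Gamma_{m-1}$, by (P2). Computing with $\gamma_{\ub}$, we get for $1\leq k\leq m$
$$\sigma_k(Y_j)=\frac\Lambda2|\pi_j|^2\Big(\sigma_{k-1}\big(Q[v_j]_{|\ker\pi_j}\big)+o(1)\Big)+O(1)\longrightarrow+\infty.$$
So $Y_j\in\mathcal A$ in this case too. Thus $\ub$ is a subsolution, and (b) follows from (a).\qed

\appendix
\section{Computations on second fundamental forms}\label{app ff}
Let $II^S$ and $II^H$ be the second fundamental forms of $\partial\Omega$ for $g_S$ and $g_H$, with respect to the inner normal. For every $C^2$ function $u$ equal to $\varphi$ on $\partial\Omega$, we have on $T\partial\Omega\simeq T\Sigma$
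\begin{equation}\label{bdry formula}
Q[u]=Q[\varphi]+(\varphi_\nn-u_\nn)\big(II^S-(\log\mu)_\nn\gamma_\varphi\big)=-\mu^{-2}\langle II,\nabla^Su+\partial_t\rangle.
\end{equation}
The first equality follows from $\nabla^Sd(u-\varphi)=-(u-\varphi)_\nn II^S$ on $T\partial\Omega$. The second follows from (\ref{graph}) and (\ref{hprime}) when $u$ is spacelike. It extends to all $u$ because both sides are affine in $u_\nn$.

\begin{proof}[Proof of Corollary \ref{coro}]
By Theorem \ref{main}(b), (P1) and (P2), it suffices to write $\chi$ as a positive multiple of $Q[\varphi]_{|T\partial\Omega}$ plus a nonnegative form.

(i) By (\ref{ell}) and (\ref{bdry formula}),
$$\mu^{-2}\chi=Q[\varphi]+b\big(II^S-(\log\mu)_\nn\gamma_\varphi\big).$$
We have $0\leq\gamma_\varphi\leq g_S$ and $\mu^{-1}II^H=II^S-(\log\mu)_\nn g_S$. So the form in parentheses is at least $II^S$ where $\mu_\nn\leq0$, and at least $\mu^{-1}II^H$ where $\mu_\nn>0$. If $\Omega$ is $g_S$-convex and contains $0$, it is star-shaped about $0$. Then $\mu_\nn\leq0$, and $II^H\geq0$.

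(ii) Let $N_0$ and $\eta_0$ be the future normal and the inner conormal of the graph of $\varphi$. Then $\ell$ is a positive multiple of $\eta_0-N_0$. The form $\langle II,\eta_0\rangle$ is nonnegative by assumption, and $-\langle II,N_0\rangle$ is a positive multiple of $Q[\varphi]$.
\end{proof}

\section{Some algebraic properties of the curvature operators}\label{app alg}
The following facts are standard \cite{CNS,Ga,XJW}. Let $\lambda\in\Gamma_m$ with $\lambda_1\geq\cdots\geq\lambda_n$, and let $F_i$, $\tau$ and $\lambda_-$ be as above.

\smallskip
(P1) As a set of vectors or of forms, $\Gamma_m$ is an open convex cone, stable under the addition of nonnegative elements. On it, $\sigma_m^{1/m}$ is increasing and concave. In particular
\begin{equation}\label{garding}
\sum_iF_iY_{ii}\geq m\,\sigma_m(\lambda)^{1-1/m}\sigma_m(Y)^{1/m}\quad\mbox{ for all }Y\in\Gamma_m.
\end{equation}

(P2) The restriction to a hyperplane of a form in $\Gamma_m$ lies in $\Gamma_{m-1}$. Hence $F_i>0$ and $\sigma_{m-2}(\lambda|ij)>0$, and every sum of at least $n-m+1$ entries of $\lambda$ is positive. In particular $\lambda_m>0$ and $\lambda_-\leq(n-m)\lambda_m$.

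(P3) We have $\tau=(n-m+1)\sigma_{m-1}\geq c\,\sigma_m^{1-1/m}$, $\sigma_{m-1}\geq\lambda_1\cdots\lambda_{m-1}$ and $n\lambda_1F_1\geq m\sigma_m$. If $\lambda_i\leq0$, then $F_i\geq\sigma_{m-1}\geq\tau/n$.

(P4) For every $\xi\in\R^n$ there are real numbers $\rho_1,\ldots,\rho_m$ such that $\sigma_m(\lambda+s\xi)=\sigma_m(\lambda)\prod_k(1+s\rho_k)$. Moreover $\lambda+s\xi\in\Gamma_m$ whenever $|s|\max_k|\rho_k|<1$.

\begin{lem}\label{alg}
With constants depending only on $n$ and $m$, the following hold.
\begin{enumerate}
\item[(a)] If $\lambda_n<0$, then $F_i\lambda_i^2\geq c\,\tau\lambda_-^2$ for $i\in\{1,\ldots,m,n\}$.
\item[(b)] $F_1\lambda_1^2\leq\big(1+\frac1{2m}\big)\lambda_1\sigma_m+C\tau\lambda_-^2$.
\item[(c)] For all $\xi\in\R^n$,
$$-D^2\sigma_m(\xi,\xi)\geq\Big(1+\frac1m\Big)\frac{\sigma_m\,\xi_1^2}{(\lambda_1+2n\lambda_m)^2}-\frac2{\sigma_m}\Big(\sum_iF_i\xi_i\Big)^2.$$
\item[(d)] Let $Y\in\Gamma_m$ be a form with $Y(e,e)\leq-\Lambda<0$ for a unit vector $e$, and let $\pi$ be the orthogonal projection onto $e^\perp$. Then $Y(\pi\,\cdot,\pi\,\cdot)-\frac\Lambda nI\in\Gamma_m$.
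\end{enumerate}
\end{lem}
The identity used for (a) also appears in \cite[Section 3]{Yang}. Part (c) is an explicit inequality of the same kind as the constrained concavity estimate of \cite[Section 3]{Yan}.

\begin{proof}
(a) For $i=n$ use (P3). For $i\leq m$ put $a_k=\sigma_k(\lambda|in)$, so that $F_i=a_{m-1}-\lambda_-a_{m-2}$ and $F_n=a_{m-1}+\lambda_ia_{m-2}$. Newton's inequality $a_{m-2}a_m\leq\frac{m-1}ma_{m-1}^2$, which is valid for all real vectors, gives
$$F_iF_n=a_{m-1}^2+a_{m-2}(\sigma_m-a_m)\geq a_{m-1}^2/m.$$
Since $F_i>0$, we have $a_{m-2}<a_{m-1}/\lambda_-$. With (P2), this gives $F_n\leq n\lambda_ia_{m-1}/\lambda_-$. Hence $F_i\lambda_i^2\geq F_n\lambda_-^2/(mn^2)$.

(b) Let $\lambda'=(\lambda|1)$ and $\mathbf 1=(1,\ldots,1)$. By (P2) and (P3), for $0\leq s\leq\lambda_-$ we have
$$|\sigma_{m-2}(\lambda'+s\mathbf 1)|\leq C\lambda_2\cdots\lambda_{m-1}\leq C\tau/\lambda_1.$$
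Taylor's formula therefore gives
$$0\leq\sigma_m(\lambda'+\lambda_-\mathbf 1)\leq\sigma_m(\lambda')+n\lambda_-F_1+C\lambda_-^2\tau/\lambda_1.$$
Substitute $\sigma_m(\lambda')=\sigma_m-\lambda_1F_1$ and multiply by $\lambda_1$. The result follows from $n\lambda_-\lambda_1F_1\leq\frac1{2m+1}F_1\lambda_1^2+C\tau\lambda_-^2$.

(c) In the notation of (P4), put $\rho=\max_k|\rho_k|$ and $p=\sum_k\rho_k=\sigma_m^{-1}\sum_iF_i\xi_i$. By the Cauchy--Schwarz inequality,
$$-\frac{D^2\sigma_m(\xi,\xi)}{\sigma_m}=\sum_k\rho_k^2-p^2\geq\rho^2+\frac{(\rho-|p|)^2}{m-1}-p^2\geq\Big(1+\frac1m\Big)\rho^2-2p^2.$$
The linear forms $l_0(x)=x_m+\cdots+x_n$ and $l_1(x)=x_1+l_0(x)$ are positive on $\Gamma_m$ by (P2). So (P4) gives $|l_j(\xi)|\leq\rho\,l_j(\lambda)$ for $j=0,1$. Therefore $|\xi_1|=|l_1(\xi)-l_0(\xi)|\leq\rho(\lambda_1+2n\lambda_m)$.

(d) Let $\lambda'$ be the eigenvalues of $Y$ on $e^\perp$. Averaging $Y$ with its reflection in $e^\perp$ and using (P1), we get $(\lambda',-\Lambda)\in\Gamma_m$. So $\lambda=(\lambda',0)$ lies in $\Gamma_m$, and $\sigma_m(\lambda)>\Lambda\sigma_{m-1}(\lambda)$. Apply (P4) with $\xi=\mathbf 1$. The $\rho_k$ are nonnegative, and their sum is $(n-m+1)\sigma_{m-1}/\sigma_m<n/\Lambda$. Hence $\lambda-\frac\Lambda n\mathbf 1\in\Gamma_m$.
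\end{proof}

\begin{thebibliography}{99}
\bibitem{Bar} R. Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Comm. Math. Phys. 94 (1984), 155--175.
\bibitem{BaSi} R. Bartnik, L. Simon, \emph{Spacelike hypersurfaces with prescribed boundary values and mean curvature}, Comm. Math. Phys. 87 (1982), 131--152.
\bibitem{Bay1} P. Bayard, \emph{Dirichlet problem for space-like hypersurfaces with prescribed scalar curvature in $\R^{n,1}$}, Calc. Var. 18 (2003), 1--30.
\bibitem{Bay2} P. Bayard, \emph{The Dirichlet problem for the prescribed scalar curvature in Anti-de Sitter space}, arXiv:2606.07360.
\bibitem{BCD} S. Brendle, K. Choi, P. Daskalopoulos, \emph{Asymptotic behavior of flows by powers of the Gaussian curvature}, Acta Math. 219 (2017), 1--16.
\bibitem{CNS} L. Caffarelli, L. Nirenberg, J. Spruck, \emph{The Dirichlet problem for nonlinear second order elliptic equations, III}, Acta Math. 155 (1985), 261--301.
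\bibitem{De} Ph. Delano\"e, \emph{The Dirichlet problem for an equation of given Lorentz--Gaussian curvature}, Ukrainian Math. J. 42 (1990), 1538--1545.
\bibitem{Ga} L. G{\aa}rding, \emph{An inequality for hyperbolic polynomials}, J. Math. Mech. 8 (1959), 957--965.
\bibitem{Ge} C. Gerhardt, \emph{Hypersurfaces of prescribed scalar curvature in Lorentzian manifolds}, J. Reine Angew. Math. 554 (2003), 157--199.
\bibitem{GT} D. Gilbarg, N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.
\bibitem{Gu} B. Guan, \emph{The Dirichlet problem for Monge--Amp\`ere equations in non-convex domains and spacelike hypersurfaces of constant Gauss curvature}, Trans. Amer. Math. Soc. 350 (1998), 4955--4971.
\bibitem{GJ} M. Guo, H. Jiao, \emph{The Dirichlet problem for a class of curvature equations in Minkowski space}, arXiv:2409.03308.
\bibitem{IL} H. Ishii, P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990), 26--78.
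\bibitem{RW1} C. Ren, Z. Wang, \emph{On the curvature estimates for Hessian equations}, Amer. J. Math. 141 (2019), 1281--1315.
\bibitem{RW2} C. Ren, Z. Wang, \emph{The global curvature estimate for the $n-2$ Hessian equation}, Calc. Var. 62 (2023).
\bibitem{Ri} R. Richberg, \emph{Stetige streng pseudokonvexe Funktionen}, Math. Ann. 175 (1968), 257--286.
\bibitem{Tr} N. Trudinger, \emph{On the Dirichlet problem for Hessian equations}, Acta Math. 175 (1995), 151--164.
\bibitem{Ur} J. Urbas, \emph{The Dirichlet problem for the equation of prescribed scalar curvature in Minkowski space}, Calc. Var. 18 (2003), 307--316.
\bibitem{Wa} B. Wang, \emph{The Dirichlet problem for the prescribed curvature equations in Minkowski space}, arXiv:2503.20656.
\bibitem{XJW} X.-J. Wang, \emph{The $k$-Hessian equation}, Lecture Notes in Math. 1977, Springer, 2009, 177--252.
\bibitem{Yan} J. Yan, \emph{Global curvature estimates for $\sigma_k$ curvature equations with $k\geq n/2$}, arXiv:2608.25665.
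\bibitem{Yang} F. Yang, \emph{Global curvature estimates for $k$-convex hypersurfaces}, arXiv:2609.15858.
\end{thebibliography}

\end{document}
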